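\documentclass[leqno,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=1.1in]{geometry}

\newtheorem{thm}[subsection]{Theorem}
\newtheorem{prop}[subsection]{Proposition}
\newtheorem{lem}[subsection]{Lemma}
\newtheorem{cor}[subsection]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[subsection]{Definition}
\newtheorem{rem}[subsection]{Remark}
\newtheorem{art}[subsection]{}

\newcommand{\bP}{\mathbf P}
\newcommand{\bA}{\mathbf A}
\newcommand{\bB}{\mathbf B}
\newcommand{\bF}{\mathbf F}
\newcommand{\bZ}{\mathbf Z}
\newcommand{\sH}{\mathscr H}
\newcommand{\sL}{\mathscr L}
\newcommand{\sO}{\mathscr O}
\newcommand{\sA}{\mathscr A}
\newcommand{\sF}{\mathscr F}
\newcommand{\an}{{\rm an}}
\newcommand{\sm}{{\rm sm}}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\Fr}{Fr}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
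\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\End}{End}

\title[On the non-archimedean Ax--Lindemann theorem]{On the Ax--Lindemann theorem for non-archimedean uniformizations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the Ax--Lindemann--Weierstrass theorem for Drinfeld modular varieties of arbitrary rank, for compact quotients of Drinfeld's symmetric spaces, for Mumford curves, and for products of such varieties. There is no restriction on the characteristic, and the Schottky groups need not be arithmetic. The main tools are a continuation theorem across the boundary of the covering space and a local Bertini theorem.
\end{abstract}

\keywords{Ax--Lindemann theorem, Drinfeld modular varieties, Mumford curves, non-archimedean uniformization}
\subjclass{Primary 14G22; Secondary 11G09, 11J91, 14G35}

\maketitle

\section{Introduction}

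An Ax--Lindemann theorem determines the Zariski closure of the image of an algebraic variety under a transcendental covering map. For the exponential map, this goes back to Ax \cite{Ax}. For Shimura varieties, the corresponding statement was known as the hyperbolic Ax--Lindemann conjecture. It was proved by Pila \cite{Pila} for products of modular curves, by Ullmo and Yafaev \cite{UY} in the compact case, by Pila and Tsimerman \cite{PT} for Siegel modular varieties, and by Klingler, Ullmo and Yafaev \cite{KUY} in general. It is the main geometric ingredient in the o-minimal approach to the Andr\'e--Oort conjecture.

The same problem arises for non-Archimedean uniformizations, most notably for Drinfeld modular varieties, which play the role of Shimura varieties over function fields. Chambert-Loir and Loeser \cite{CLL} solved it for products of Mumford curves over a finite extension of $\mathbf Q_p$, provided that the Schottky groups can be defined over a number field. This hypothesis comes from their use of the point counting theorem of Cluckers, Comte and Loeser \cite{CCL}. In characteristic zero, there is also the differential approach of Bl\'azquez-Sanz, Casale, Freitag and Nagloo \cite{BCFN}, which applies to uniformizers of curves without any arithmetic hypothesis. We therefore claim no priority for products of curves in characteristic zero. To our knowledge, the problem has remained open for Drinfeld modular varieties of higher rank, and for general products in positive characteristic.

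We solve the problem for all of these varieties, and also for compact quotients of Drinfeld's symmetric spaces, by one method which works in every characteristic.

\subsection*{Uniformized varieties}
Let $C$ be an algebraically closed field, complete for a nontrivial non-Archimedean absolute value. A \emph{uniformized variety} is a smooth variety $X$ over $C$ together with a presentation $\pi\colon\Omega\to\Gamma\backslash\Omega=X^\an$. Here $\Omega$ is the complement in a projective space $P$ of a compact set $\sH$ of hyperplanes, and we are in one of the following three cases.
\begin{enumerate}
\item[(I)] \emph{Mumford curves.} The group $\Gamma\subset\PGL_2(C)$ is a Schottky group of rank at least $2$, and $\sH\subset \bP^1(C)$ is its limit set \cite{GvdP}.
\item[(II)] \emph{Compact quotients.} We are given a local field $K\subset C$ and $r\geq2$. The set $\sH$ consists of the $K$-rational hyperplanes of $\bP^{r-1}$, so that $\Omega$ is Drinfeld's symmetric space, and $\Gamma\subset\PGL_r(K)$ is a torsion-free cocompact lattice. Then $X$ is projective \cite{Mustafin}.
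\item[(III)] \emph{Drinfeld modular varieties.} We are given a global function field $F$ and a place $\infty$, and $A\subset F$ is the ring of functions regular away from $\infty$. The field $C$ is the completed algebraic closure of $K=F_\infty$, and $\Omega$ is as in (II). The variety $X$ is a component of the moduli space of Drinfeld $A$-modules of rank $r$ with a full level structure of level $0\neq\mathfrak n\subsetneq A$, and $\Gamma\subset\GL_r(F)$ is the corresponding congruence subgroup \cite{Drinfeld}.
\end{enumerate}
For a product $X=X_1\times\dots\times X_s$ of uniformized varieties, we write $P$, $\Omega$, $\Gamma$ and $\pi$ for the products of the corresponding objects. For a closed subvariety $V\subset P$, we set $V_\Omega=V^\an\cap\Omega$.

\subsection*{The Ax--Lindemann theorem}
Let $\Fr$ be the endomorphism of projective space which raises the coordinates to the $p$-th power if $C$ has characteristic $p>0$. In characteristic zero, let $\Fr$ be the identity. A \emph{twisted diagonal} in $\prod_{j\in J}P_j$ is the image of a morphism
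\[
\bP^n\longrightarrow\prod_{j\in J}P_j,\qquad t\longmapsto \bigl(g_j(\Fr^{e_j}t)\bigr)_{j\in J},
\]
where $n\geq1$, $e_j\geq 0$, and the $g_j$ are linear embeddings. If $J$ has one element, this is just a linear subspace. We call $Y\subset P$ \emph{geodesic} if it is a product of points and twisted diagonals with respect to a partition of $\{1,\dots,s\}$. We call $Y$ \emph{weakly special} if moreover $Y_\Omega$ is an irreducible component of the preimage of a closed subvariety of $X$. This subvariety is then equal to $\pi(Y_\Omega)$.

\begin{thm}\label{intro:main}
Let $X$ be a product of uniformized varieties and let $V\subset P$ be a closed subvariety meeting $\Omega$. Then there is a weakly special subvariety $Y\supset V$ such that the Zariski closure of $\{(z,\pi(z))\mid z\in V_\Omega\}$ in $P\times X$ is $V\times\pi(Y_\Omega)$.
\end{thm}

We will deduce this from Theorem \ref{thm:products}. In particular, the Zariski closure of $\pi(V_\Omega)$ is $\pi(Y_\Omega)$. Hence, for a closed subvariety $Z\subset X$, the subvarieties $V\subset P$ which are maximal with $\emptyset\neq V_\Omega\subset\pi^{-1}(Z)$ are weakly special. This is the traditional form of the Ax--Lindemann theorem.

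\subsection*{Drinfeld modular varieties}
For a single factor of type (III), the result takes the following form, proved in Theorem \ref{thm:modular}.

\begin{thm}\label{intro:modular}
Let $X$ be a Drinfeld modular variety of rank $r$ and let $V\subset\bP^{r-1}$ be a closed subvariety of positive dimension meeting $\Omega$. Then the Zariski closure of $\pi(V_\Omega)$ is a Drinfeld modular subvariety. It is all of $X$ unless $V$ lies in an eigenspace of a non-scalar matrix in $M_r(F)$.
\end{thm}

For products of modular curves, we get in Corollary \ref{cor:j} the function field counterpart of the theorem of Pila.

\begin{cor}\label{intro:j}
Let $j$ be the Drinfeld modular invariant for $\bF_q[T]$. Let $z_1,\dots,z_s$ be nonconstant rational functions on a variety $S$ over $C$ which lie in pairwise distinct orbits of $\PGL_2(\bF_q(T))$. Then $j(z_1),\dots,j(z_s)$ are algebraically independent over $C(S)$.
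\end{cor}

\subsection*{Compact quotients}
For type (II), we use neither a moduli interpretation nor arithmeticity. The following is shown in Theorem \ref{thm:compact}.

\begin{thm}\label{intro:compact}
Let $X$ be a compact quotient of Drinfeld's symmetric space over $K$, and let $V$ be a closed subvariety of positive dimension meeting $\Omega$. Then the Zariski closure of $\pi(V_\Omega)$ is the image of $\bP(W)_\Omega$ for a linear subspace $W\subset C^r$. Moreover, $\bP(W)_\Omega$ is Drinfeld's symmetric space over a finite extension of $K$.
\end{thm}

\subsection*{Continuation across the boundary}
Let $Z$ be the Zariski closure of $\pi(V_\Omega)$. We first show that an open part of $\pi^{-1}(Z)$ is swept out by translates of $V$. These translates are complete, so this part of $\pi^{-1}(Z)$ extends analytically across some hyperplane of $\sH$ (Theorem \ref{thm:continuation}). We then magnify the extension near a boundary point and move it back by elements of $\Gamma$.

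This plan is taken from Mok \cite{Mok}, who used it for quotients of the complex unit ball. The strict pseudoconvexity and the K\"ahler geometry in his argument are not available here. We use instead a local Bertini theorem (Theorem \ref{thm:bertini}), which shows that the magnified limits are cones. In case (III), we also need that the projective structure of $X$ is algebraic to all orders, and the monodromy theorem of Breuer and Pink \cite{BP}.

\begin{rem}
We do not treat irreducible lattices in products of several groups. Nor do we treat the Ax--Schanuel problem, where $V$ is replaced by an arbitrary analytic germ.
\end{rem}

\section{Preliminaries}

\subsection{Conventions}
Varieties and subvarieties are irreducible and reduced. Analytic spaces are good strictly $C$-analytic spaces in the sense of Berkovich \cite{Berkovich}, and we often omit the superscript ``an''. A \emph{point} is a $C$-rational point unless we speak of Berkovich points. Convergence of points refers to the topology defined by the absolute value of $C$. A \emph{polydisc} is a closed polydisc with radii in $|C^\times|$, possibly of dimension zero. Every smooth point has a basis of polydisc neighbourhoods. For irreducible components, we refer to \cite{Conrad} and \cite[\S1.5]{Ducros}.

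We write $\bP(W)$ for the space of lines in $W$. A morphism to $\bP(W)$ is \emph{nondegenerate} if its image lies in no hyperplane. For types (II) and (III), ``rational'' means $K$-rational, and $\varpi$ is a uniformizer of $K$.

\subsection{The rank of a morphism}\label{rank}
Inseparable morphisms cannot be avoided, so we measure ranks by fibre dimensions. Let $f\colon M\to S$ be a morphism of analytic spaces with $M$ irreducible. The fibre dimension is upper semicontinuous for the Zariski topology of $M$ \cite{DucrosVar}. We call a point \emph{general for $f$} if the fibre dimension takes its minimal value $\delta$ there, and we put $\rk f=\dim M-\delta$.

For a Berkovich point $x$, let $d(x)$ be the sum of the residual transcendence degree and the rational rank of its completed residue field over $C$. This invariant is additive in towers, and the dimension of a space is its maximum \cite[\S1.4]{Ducros}. It follows that $\rk f=\max_x d(f(x))$, and that the maximum is attained whenever $d(x)=\dim M$. We will use the following facts.
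\begin{enumerate}
\item[(a)] The rank is unchanged by restriction to a nonempty irreducible analytic domain. It does not increase under composition on either side, and $\rk f\leq\dim S$.
\item[(b)] Suppose that $S$ is irreducible and $\rk f=\dim S$. Then $f(M)$ is Zariski dense in $S$, and $\rk(g\circ f)=\rk g$ for every morphism $g$ defined on a dense Zariski open subset of $S$.
\item[(c)] Suppose that $f'=g\circ f$ has the same rank as $f$. Then $f$ is constant on the germ of the fibre of $f'$ at any point which is general for $f'$. Indeed, the fibres of $f$ lie in those of $f'$ and have at least the same dimension.
\item[(d)] A nonconstant function on a polydisc is open on points. So is a quasi-finite morphism between smooth spaces of the same dimension. By slicing, a morphism of rank $n$ from a polydisc to $\bP^n$ has an $n$-dimensional polydisc in its image.
\end{enumerate}

\subsection{Complements of hyperplanes}\label{complements}
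Let $\sH$ be a compact set of hyperplanes in $\bP^{r-1}$. On the Berkovich projective space, consider the infimum of the functions $|\ell(z)|/(\|\ell\|\cdot\|z\|)$, where $\ell$ runs through the equations of the members of $\sH$. It is continuous, and it is positive exactly on the complement $\Omega$ of these hyperplanes. Thus $\Omega$ is open, and for every compact $\Sigma\subset\Omega$ there is $\kappa>0$ with
\begin{equation}\label{eq:compact}
\kappa\,\|\ell\|\cdot\|z\|\leq|\ell(z)|\leq\|\ell\|\cdot\|z\|\qquad(z\in\Sigma).
\end{equation}

\begin{lem}\label{lem:connected}
Let $\Omega=\prod\Omega_i\subset P=\prod P_i$ be a product of complements of compact sets $\sH_i$ of hyperplanes. Let $M$ be a polydisc or a smooth variety, and let $\Phi=(\Phi_i)\colon M\to P$ be a morphism such that no $\Phi_i(M)$ lies in a member of $\sH_i$. Then $\Phi^{-1}(\Omega)$ is irreducible, and its points are dense in $M(C)$.
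\end{lem}

\begin{proof}
The open set $\Phi^{-1}(\Omega)$ contains the Gauss point of every polydisc neighbourhood in $M$. It therefore contains a $C$-rational point of every such polydisc, which gives the density.

Any two points of $\Phi^{-1}(\Omega)$ lie in the image of a disc or of a smooth algebraic curve mapping to $M$. No member of any $\sH_i$ contains the image of this curve. So the preimage of $\Omega$ is obtained from the curve by removing a closed set of points of type $1$, and it is connected. Hence $\Phi^{-1}(\Omega)$ is connected. Being regular, it is irreducible.
\end{proof}

In particular, $V_\Omega$ is irreducible for every closed subvariety $V\subset P$ meeting $\Omega$.

\subsection{Products of uniformized varieties}\label{setting}
It is convenient to allow parameters. From now on,
\[
X=X_0\times X_1\times\dots\times X_s,
\]
where $X_1,\dots,X_s$ are uniformized varieties and $X_0=\Omega_0=P_0$ is a projective space, possibly a point, with $\Gamma_0$ trivial and $\sH_0$ empty.

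For $i\geq1$, the set $\sH_i$ has no isolated points and is Zariski dense in the dual projective space. For type (I), every orbit of $\Gamma_i$ in $\Omega_i(C)$ accumulates at every limit point \cite{GvdP}. For types (II) and (III), the image of $\Gamma_i$ in $\PGL_r(K)$ is a lattice; in case (III), this is reduction theory \cite{Harder}. If $\dim X_i=1$, then a subgroup of finite index in $\Gamma_i$ has no finite orbit in $\bP^1(C)$.

The map $\pi$ is a local isomorphism at every point. The space $X^\an$ is covered by quotients of affinoid domains of $\Omega$ by their finite stabilizers, so $\Gamma$-stable Zariski closed subsets of $\Omega$ descend to $X^\an$. Let $Z\subset X$ be a closed subvariety. Since $Z^\an$ is irreducible, $\Gamma$ permutes the irreducible components of $\pi^{-1}(Z)$ transitively. Each of them has dimension $\dim Z$ and maps onto $Z$.

\subsection{Linear morphisms}\label{linear}
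We call an algebraic morphism $X_i'\to X_i$ of uniformized varieties \emph{linear} if it is induced by a linear embedding $P_i'\subset P_i$ with $\Omega_i'=P_i'\cap\Omega_i$. Finite coverings given by subgroups of $\Gamma_i$ are examples.

Let $X'\to X$ be a product of linear morphisms and let $V\subset P'$ be a closed subvariety meeting $\Omega'$. Let $Z'$ and $Z$ be the Zariski closures of the images of $V_\Omega$ in $X'$ and $X$. Then $Z'$ dominates $Z$, so $\dim Z'\geq\dim Z$. An irreducible component of the preimage of $Z'$ is contained in $\pi^{-1}(Z)$. By dimension, it is therefore an irreducible component of $\pi^{-1}(Z)$.

\subsection{Drinfeld modular subvarieties}\label{subvarieties}
Let $X$ be of type (III). Suppose that $z\in\Omega$ is an eigenvector of a non-scalar matrix $\alpha\in M_r(F)$. Evaluation at $z$ embeds the rational linear forms in $C$ and turns $\alpha$ into multiplication by the eigenvalue. Hence $F'=F[\alpha]$ and $F'\otimes_FK$ are fields. If $W$ is the eigenspace containing $z$, then $\bP(W)_\Omega$ is Drinfeld's symmetric space of rank $r/[F':F]$ over $F'\otimes_FK$.

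If $\dim W\geq2$, then this inclusion induces a finite linear morphism $X'\to X$, where $X'$ is a Drinfeld modular variety for $F'$ of sufficiently deep level. The images of such morphisms are called \emph{Drinfeld modular subvarieties}; see \cite{Breuer,Hubschmid}. We count $X$ itself among them.

\section{The continuation theorem}

In this section, we extend the preimage of a Zariski closure across the boundary of $\Omega$. We use the setting of \ref{setting}, with $s\geq1$.

\begin{defn}\label{def:sheet}
Let $Z\subset X$ be a closed subvariety of dimension $m$ and let $\Xi$ be an irreducible component of $\pi^{-1}(Z)$. A \emph{sheet} of $\Xi$ is a morphism $\Phi\colon M\to P$ of rank $m$ from a polydisc such that $\Phi^{-1}(\Omega)$ is nonempty and is mapped into $\Xi$. The sheet \emph{crosses the boundary} if $\Phi_1(M)$ meets a member of $\sH_1$.
\end{defn}

If we only require that $\Phi^{-1}(\Omega)$ is mapped into $\pi^{-1}(Z)$, then Lemma \ref{lem:connected} shows that some $\Gamma$-translate of $\Phi$ is a sheet of $\Xi$. By \ref{rank}(b), a closed subvariety of $P$ contains the image of a sheet if and only if it contains $\Xi$. Similarly, the rank of $(\Phi_j)_{j\in J}$ is the dimension of the image of $Z$ in $\prod_{j\in J}X_j$.

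\begin{thm}[Continuation Theorem]\label{thm:continuation}
Let $V\subset P$ be a closed subvariety meeting $\Omega$ whose projection to $P_1$ is not constant. Let $Z$ be the Zariski closure of $\pi(V_\Omega)$. Then every irreducible component of $\pi^{-1}(Z)$ has a sheet which crosses the boundary.
\end{thm}

The proof rests on the algebraicity of the projective structure. Let $X$ be a single uniformized variety for the moment. If $\Gamma$ lifts to $\GL_r(C)$, then $\sO(1)$ descends to a line bundle on $X^\an$. For $k\geq1$, the $k$-jets of the linear forms then span an analytic subbundle $\sL_k$ of rank $r$ in the jet bundle $J^k(\sO(1))$. Here a $k$-jet is a germ modulo the $(k+1)$-st power of the maximal ideal.

\begin{lem}\label{lem:jets}
After replacing $X$ by a finite covering of the same type, $\sO(1)$ descends to an algebraic line bundle on $X$, and all the subbundles $\sL_k$ are algebraic.
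\end{lem}

The series $f_j$ in the proof are values of twists of Anderson's generating functions \cite{Anderson}.

\begin{proof}
For types (I) and (II), the preimage of $\Gamma$ in $\SL_r(C)$ is a finitely generated linear group, hence residually finite. So a subgroup of finite index in $\Gamma$ lifts. Since $X$ is projective, the claim follows from GAGA.

For type (III), the bundle $\sO(1)$ is the Lie algebra of the universal Drinfeld module. Over $\Omega$, the period lattice consists of linear forms, and these span all linear forms over $C$ \cite{Drinfeld}.

Assume first that $A=\bF_q[T]$. We trivialize the universal Drinfeld module on a Zariski open subset of $X$. Then $T$ acts by $Tx+\sum_{i=1}^rg_ix^{q^i}$ with regular functions $g_i$. Let $e$ be its exponential function and let $\lambda$ be an element of the period lattice, viewed as an analytic function on the preimage of our open set. The functions $x_n=e(\lambda/T^n)$ satisfy $x_0=0$ and
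\begin{equation}\label{eq:recursion}
x_n=Tx_{n+1}+\sum_{i=1}^rg_i\,x_{n+1}^{q^i},
\end{equation}
and $T^nx_n\to\lambda$ uniformly on affinoid domains. For $j\geq1$, we may thus define
\[
f_j=\sum_{n\geq0}T^nx_{n+1}^{q^j}=\Bigl(\sum_{n\geq0}T^{n/q^j}x_{n+1}\Bigr)^{q^j}.
\]
We multiply \eqref{eq:recursion} by $T^n$ and sum over $n$, and we do the same with the $q^j$-th power of \eqref{eq:recursion}. This gives
\[
\lambda=-\sum_{i=1}^rg_if_i,\qquad (T-T^{q^j})f_j=\sum_{i=1}^rg_i^{q^j}f_{i+j}.
\]
By induction on $N\geq1$, we get $\lambda=\sum_{j=N}^{N+r-1}G_{N,j}f_j$, where the $G_{N,j}$ are polynomials in the $g_i$ which do not depend on $\lambda$.

If $q^N>k$, then each of these $f_j$ has the $k$-jet of a constant at every point. So the fibres of $\sL_k$ lie in the span of the $k$-jets of the $r$ regular functions $G_{N,j}$. Since $\sL_k$ has rank $r$, these jets form a frame of $\sL_k$, and hence $\sL_k$ is algebraic.

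For general $A$, choose a nonconstant $T\in A$. After deepening the level, restriction to $\bF_q[T]$ defines a linear morphism from $X$ to a Drinfeld modular variety for $\bF_q[T]$. Then $\sL_k$ is the image of the pullback of the corresponding bundle under restriction of jets, so it is algebraic.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:continuation}]
By \ref{linear}, we may assume that the conclusion of Lemma \ref{lem:jets} holds for $X_1,\dots,X_s$. Let $G$ be the product of the general linear groups acting on $P_1,\dots,P_s$; it acts trivially on $P_0$. Let $\sF\to X$ be the product of the frame bundles of the bundles $\sL_1$ of these factors. This is an algebraic variety with $\sF^\an=\Gamma\backslash(\Omega\times G)$. The class of $(z,g)$ determines the germ of a chart
\[
c=g\circ\pi^{-1}\colon(X,x)\longrightarrow(P,gz),\qquad x=\pi(z).
\]
The truncations $\sL_k\to\sL_1$ are algebraic isomorphisms. Hence the $k$-jet of $c$ depends algebraically on the point of $\sF$.

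The condition $c(x)\in V^\sm$ defines a locally closed subset $\sF_V$ of $\sF$. Over $\sF_V$, the $k$-th infinitesimal neighbourhoods of $x$ in $c^{-1}(V)$ form an algebraic family of subschemes of $X$ which is finite and flat. To be contained in $Z$ is a closed condition on the members of this family. Intersecting over all $k$, we see that
\[
\sF_{V,Z}=\{(x,c)\in\sF_V\mid\text{the germ of $c^{-1}(V)$ at $x$ lies in $Z$}\}
\]
is Zariski closed in $\sF_V$. Its image in $Z$ contains $\pi(V^\sm\cap\Omega)$, as we see by taking $g=1$. So one of its irreducible components dominates $Z$.

Let $M_0$ be a small polydisc neighbourhood of a smooth point of this component, and lift it to a morphism $t\mapsto(z(t),g(t))$ to $\Omega\times G$. The map $t\mapsto z(t)$ has rank $m=\dim Z$. Consider
\[
\Phi\colon M_0\times V^\sm\longrightarrow P,\qquad(t,v)\longmapsto g(t)^{-1}v.
\]
For every point $t$, the space $(g(t)^{-1}V)_\Omega$ is irreducible by Lemma \ref{lem:connected}, and its germ at $z(t)$ lies in $\pi^{-1}(Z)$. So all of it lies in $\pi^{-1}(Z)$. Thus $\Phi$ maps the nonempty open set $\Phi^{-1}(\Omega)$ into $\pi^{-1}(Z)$, and $\rk\Phi\leq m$. Equality holds because $\Phi(t,g(t)z(t))=z(t)$.

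The image of $V^\sm$ in $P_1$ contains a projective curve minus finitely many points. As $\sH_1$ is Zariski dense, one of its members avoids these points, and hence meets the image of $V^\sm$. The same holds for $g(t)^{-1}V^\sm$. So there is a point at which $\Phi_1$ takes a value in a member of $\sH_1$. We restrict $\Phi$ to a polydisc neighbourhood $M$ of this point. Since $M_0\times V^\sm$ is irreducible, Lemma \ref{lem:connected} applies to $M$. After a translation by $\Gamma$, we get a sheet of the given component which crosses the boundary.
\end{proof}

\section{The local Bertini theorem}

We now study the intersection of a sheet with a general hyperplane. In this section, $M$ is a polydisc of dimension $d$ and $f\colon M\to\bP(W)$ is a nondegenerate morphism, where $n=\dim\bP(W)\geq1$. Line bundles on $M$ are trivial, so we may also view $f$ as a morphism to $W\setminus\{0\}$.

\begin{art}[Branches]\label{branches}
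The incidence space
\[
I=\{(\ell,\mu)\in(W^\vee\setminus\{0\})\times M\mid\ell(f(\mu))=0\}
\]
is the complement of the zero section in a vector bundle over $M$, so it is irreducible. Its fibre over $\ell$ is a hypersurface $M_\ell\subset M$, possibly empty. A \emph{branch} of $M_\ell$ is a polydisc neighbourhood $B$ of a point in the smooth locus of the reduced space of $M_\ell$.

We say that a property holds for \emph{general branches} if there is a Zariski closed subset $N\subsetneq I$ such that it holds whenever $\{\ell\}\times B$ is disjoint from $N$. For example, suppose that $f$ factors through a morphism $\Phi$. Then $M_\ell$ is a union of fibres of $\Phi$. Removing the points which are not general for $\Phi$, we get
\begin{equation}\label{eq:drop}
\rk(\Phi|_B)=\rk\Phi-1\qquad\text{for general branches.}
\end{equation}
\end{art}

\begin{thm}[Local Bertini Theorem]\label{thm:bertini}
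If $\rk f\geq2$, then $f(B)$ spans $\ker\ell$ for general branches $B\subset M_\ell$.
\end{thm}

For projective varieties, this is classical. Since $f$ may be transcendental and inseparable, we give a proof by counting dimensions. We begin with two lemmas on branches, which will also be used later.

\begin{lem}\label{lem:rational}
Let $N\subsetneq I$ be Zariski closed and suppose that $M_{\ell_0}\neq\emptyset$. There is a nonzero analytic function $h$ on a polydisc neighbourhood of $\ell_0$ such that $M_\ell$ has a branch disjoint from $N$ whenever $h(\ell)\neq0$. In particular:
\begin{enumerate}
\item Let $U\subset W^\vee$ be a finite dimensional $K$-subspace which contains $\ell_0$ and spans $W^\vee$. Then such a branch exists for almost all $\ell\in U$ near $\ell_0$.
\item If $n=1$, then such a branch exists for a suitable equation $\ell$ of any point sufficiently close to, and different from, the zero of $\ell_0$.
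\end{enumerate}
\end{lem}

\begin{proof}
By Weierstrass preparation, a point of $I$ over $\ell_0$ has an affinoid neighbourhood which is finite and surjective over $\bB\times\bB'$, compatibly with the projections to $W^\vee$. Here $\bB$ is a polydisc around $\ell_0$ and $\bB'$ is a polydisc of dimension $d-1$. The image of $N$ is Zariski closed of smaller dimension, so it lies in the zero set of a nonzero series $\sum_\nu h_\nu(\ell)y^\nu$. Any nonzero coefficient $h=h_\nu$ has the required property.

In (1), the restriction of $h$ to $U$ is a nonzero convergent power series. Its zeros form a null set by Fubini's theorem and induction on $\dim U$. In (2), the zero set of $h$ is a curve with finitely many irreducible components, so $h$ vanishes identically on only finitely many lines through the origin.
\end{proof}

\begin{lem}\label{lem:dichotomy}
Let $f'\colon M\to\bP(W')$ be a morphism and let $b\geq2$. Either $f'(B)$ spans a subspace of $W'$ of dimension $<b$ for every branch, or it spans a subspace of dimension $\geq b$ for general branches. In the first case, the space
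\[
D=\{(\ell,\mu_1,\dots,\mu_b)\mid \ell\neq0,\ \mu_i\in M_\ell,\ \text{the $f'(\mu_i)$ are linearly dependent}\}
\]
has dimension at least $n+1+b(d-1)$.
\end{lem}

\begin{proof}
Let $N$ be the set of $(\ell,\mu)\in I$ such that the fibre of $D$ over $\ell$ has dimension at least $b(d-1)$ at $(\mu,\dots,\mu)$. It is Zariski closed by semicontinuity. If $\mu$ lies on a branch $B$, then $(\ell,\mu)\in N$ if and only if $B^b$ lies in the fibre of $D$. This means that $f'(B)$ spans a subspace of dimension $<b$. So the two cases are $N=I$ and $N\neq I$. The last assertion follows since $I\to W^\vee$ has rank $n+1$.
\end{proof}

We call $v\in\bP(W)$ a \emph{vertex} of $f$ if the composition of $f$ with the projection from $v$ has smaller rank than $f$.

\begin{lem}\label{lem:vertices}
If the vertices of $f$ span $W$, then $\rk f=n$.
\end{lem}

\begin{proof}
Choose independent vertices $v_1,\dots,v_n$. Let $f_j$ be the composition of $f$ with the projection from $\langle v_1,\dots,v_j\rangle$, so that $f_0=f$. It is enough to show $\rk f_j<\rk f_{j-1}$.

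Take a point $\mu$ which is general for $f$ and $f_j$, and with $f(\mu)\notin\langle v_1,\dots,v_j\rangle$. Since $v_j$ is a vertex, there is a germ at $\mu$ which $f$ maps nonconstantly to the line through $f(\mu)$ and $v_j$. On this germ, $f_j$ is constant and $f_{j-1}$ is not. We conclude by \ref{rank}(c).
\end{proof}

\begin{lem}\label{lem:dependent}
Assume $\rk f\geq2$. For $2\leq b\leq n$, the set $D_b\subset M^b$ of tuples with linearly dependent images has codimension at least $2$.
\end{lem}

\begin{proof}
We first claim that for $0\leq c\leq n-2$, there are $c$ independent points in $f(M)$ such that the composition of $f$ with the projection from their span has rank at least $2$. By induction, shrinking $M$ at each step, it suffices to treat $c=1$ and $n\geq3$. If some point of $f(M)$ is not a vertex, we project from it. Otherwise $\rk f=n$ by Lemma \ref{lem:vertices}, and every projection has rank $n-1\geq2$. This proves the claim.

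We now argue by induction on $b$, starting from $D_1=\emptyset$. We have $D_b\neq M^b$ as $f$ is nondegenerate. Suppose that $D_b$ has an irreducible component of codimension one. By induction, it has a dense Zariski open subset $S$ on which any $b-1$ of the images are independent.

The map $S\to M^{b-1}$ which forgets $\mu_1$ has fibres of dimension at least $d-1$. At a point of $S$, any $b-1$ of the images have the same span. Therefore:
\begin{itemize}
\item[$(*)$] The preimage of $\langle f(\mu_1),\dots,f(\mu_{b-1})\rangle$ under $f$ has dimension at least $d-1$ at $\mu_1$.
\end{itemize}
On the other hand, the map $S\to M^{b-1}$ which forgets $\mu_b$ has fibres of dimension at most $d-1$, since $f$ is nondegenerate. So it has rank $(b-1)d$. Condition $(*)$ is Zariski closed on the irreducible space of independent $(b-1)$-tuples. By \ref{rank}(b), it holds for all of them. Hence the projection from any $b-2$ independent points of $f(M)$ has rank at most $1$ on $M$, contradicting the claim.
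\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:bertini}]
We apply Lemma \ref{lem:dichotomy} with $f'=f$ and $b=n$. It suffices to show that $\dim D\leq nd$.

Consider the part of $D$ where the span of the $f(\mu_i)$ has dimension $a\leq n-1$ and has, say, the basis $f(\mu_1),\dots,f(\mu_a)$. By Lemma \ref{lem:dependent}, the tuple $(\mu_1,\dots,\mu_{a+1})$ varies in a set of dimension at most $(a+1)d-2$. Each further $\mu_i$ lies in a hypersurface, and $\ell$ lies in a vector space of dimension $n+1-a$. The dimension of this part is thus at most
\[
(a+1)d-2+(n-a-1)(d-1)+(n+1-a)=nd.\qedhere
\]
\end{proof}

\section{The splitting theorem}

We return to the setting of \ref{setting}. The following result says that if a sheet crosses the boundary in the first factor only, then this factor splits off. Branches are taken with respect to $f=\Phi_1$.

\begin{thm}[Splitting Theorem]\label{thm:splitting}
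Let $Z\subset X$ be a closed subvariety. Let $\Phi\colon M\to P$ be a sheet of a component of $\pi^{-1}(Z)$ which crosses the boundary, with $\Phi_1$ nondegenerate. Assume that for general branches $B\subset M_\ell$,
\begin{enumerate}
\item $\Phi_1(B)$ spans the hyperplane $\ell=0$, and
\item $\Phi_j|_B$ is nondegenerate for all $j\geq2$.
\end{enumerate}
Then $Z=X_1\times Z'$ for a closed subvariety $Z'$ of $X'=\prod_{j\neq1}X_j$.
\end{thm}

We first isolate the required recurrence property.

\begin{art}[Recurrence]\label{recurrence}
Let $X_1$ be of type (II) or (III). For a rational form $\ell$ and $v\in K^r$ with $\ell(v)=1$, define $a\in\GL_r(K)$ by
\[
az=z+(\varpi^{-1}-1)\,\ell(z)\,v.
\]
We call $(\ell,v)$ \emph{recurrent} if there are $\gamma_k\in\Gamma_1$ and $n_k\to\infty$ with $\gamma_ka^{-n_k}\to1$ in $\PGL_r(K)$.

Fix one such matrix $a_0$, so that the others are the conjugates $ga_0g^{-1}$. The space $\Gamma_1\backslash\PGL_r(K)$ has finite invariant measure. By Poincar\'e recurrence, for almost all $g$ there are $\gamma_k$ and $n_k\to\infty$ with $\gamma_kga_0^{-n_k}\to g$. Hence almost all pairs are recurrent. By Fubini's theorem, almost every $\ell$ is \emph{recurrent} in the sense that $(\ell,v)$ is recurrent for almost all $v$.
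\end{art}

\begin{proof}[Proof of Theorem \ref{thm:splitting}]
Write $\Phi=(\Phi_1,\Phi')$ and $\Omega=\Omega_1\times\Omega'$, and put $m=\dim Z$. By Lemma \ref{lem:rational}, there are a hyperplane $H\in\sH_1$ with equation $\ell$ and a branch $B\subset M_\ell$ which satisfies (1), (2) and \eqref{eq:drop}. For types (II) and (III), we may assume that $\ell$ is rational and recurrent.

We apply Lemma \ref{lem:connected} to $B\to H\times\prod_{j\neq1}P_j$, using the rational hyperplanes of $H$ in the first factor if $\dim H>0$. After shrinking $B$, we may therefore assume that $\Phi'(B)\subset\Omega'$ and that $\Phi_1(B)$ meets no member of $\sH_1$ other than $H$. We claim that
\begin{equation}\label{eq:fibre}
\Omega_1\times\{\Phi'(\mu)\}\subset\pi^{-1}(Z)\qquad\text{for every point $\mu\in B$.}
\end{equation}

Suppose first that $X_1$ is of type (I), and let $w$ be a point of $\Omega_1$. Choose $\gamma_k\in\Gamma_1$ such that $\gamma_k^{-1}w$ tends to the limit point $\Phi_1(\mu)$. By \ref{rank}(d), there are points $\mu_k\to\mu$ of $M$ with $\Phi_1(\mu_k)=\gamma_k^{-1}w$ for large $k$. Then $\Phi(\mu_k)\in\Omega$ for large $k$, and so $(w,\Phi'(\mu_k))\in\pi^{-1}(Z)$. Passing to the limit gives \eqref{eq:fibre}.

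Now let $X_1$ be of type (II) or (III). We view $\Phi_1$ as a map to $C^r$ and put $y=\Phi_1(\mu)$. Fix $c\in C$ outside the $K$-span of the coordinates of $y$, and let $(\ell,v)$ be recurrent. The point $w=[y+cv]$ lies in $\Omega_1$. Indeed, a rational form vanishing at $w$ vanishes at $v$ by the choice of $c$. It then vanishes at $y$, so it is a multiple of $\ell$, and hence it is zero.

Choose $\mu_k\to\mu$ with $\ell(\Phi_1(\mu_k))=\varpi^{n_k}c$ for large $k$. Then
\[
a^{n_k}\Phi_1(\mu_k)=\Phi_1(\mu_k)+(1-\varpi^{n_k})\,cv\longrightarrow y+cv.
\]
Since $\Omega_1$ is open and stable under $a$, we have $\Phi(\mu_k)\in\Omega$ for large $k$. Therefore $(\gamma_k\Phi_1(\mu_k),\Phi'(\mu_k))$ lies in $\pi^{-1}(Z)$. As $\gamma_ka^{-n_k}\to1$, these points converge to $(w,\Phi'(\mu))$.

So the Zariski closed subset $\{z\in\Omega_1\mid(z,\Phi'(\mu))\in\pi^{-1}(Z)\}$ contains $[y+cv]$ for almost all $v\in K^r$ with $\ell(v)=1$. The map $v\mapsto[y+cv]$ identifies the affine space $\ell=1$ with $P_1\setminus H$. A nonzero convergent power series cannot vanish on a set of $K$-points of positive measure, and $\Omega_1$ is irreducible. This proves \eqref{eq:fibre}.

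Let $Z'\subset X'$ be the Zariski closed set of all $x'$ with $X_1\times\{x'\}\subset Z$. By \eqref{eq:fibre}, we have $\dim Z'\geq\rk(\Phi'|_B)$. Since $\Phi_1(B)\subset H$, we get
\[
m-1=\rk(\Phi|_B)\leq\dim X_1-1+\dim Z'.
\]
Thus the closed subset $X_1\times Z'$ of $Z$ has dimension at least $m$, and so it is equal to $Z$.
\end{proof}

\section{The Ax--Lindemann theorem for Drinfeld modular varieties}

In this section, $X$ is a single variety of type (III). We need the following result of Breuer and Pink.

\begin{thm}[{\cite{BP}}]\label{thm:BP}
Let $Z\subset X$ be a smooth locally closed subvariety of positive dimension. Assume that the Drinfeld module over a geometric generic point of $Z$ has endomorphism ring $A$. Let $\Delta\subset\Gamma$ be the stabilizer of an irreducible component of $\pi^{-1}(Z)$. Then the closure of $\Delta$ in $\SL_r$ of the finite ad\`eles of $F$ is open. In particular, $\Delta$ is Zariski dense in $\SL_r$.
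\end{thm}

\begin{thm}\label{thm:modular}
Let $V\subset\bP^{r-1}$ be a closed subvariety of positive dimension meeting $\Omega$.
\begin{enumerate}
\item If $V$ lies in no eigenspace of a non-scalar matrix in $M_r(F)$, then $\pi(V_\Omega)$ is Zariski dense in $X$.
\item In general, there is a linear morphism $X'\to X$, with $X'$ of type {\rm(III)} and $V\subset P'$, such that the image of $V_\Omega$ is Zariski dense in $X'$.
\end{enumerate}
\end{thm}

\begin{proof}
Part (2) follows from (1) by \ref{subvarieties} and induction on $r$. To prove (1), let $Z$ be the Zariski closure of $\pi(V_\Omega)$, let $\Xi\supset V_\Omega$ be an irreducible component of $\pi^{-1}(Z)$, and let $\Delta$ be its stabilizer.

Suppose that the geometric generic endomorphism ring over $Z$ is larger than $A$. By specialization, the same holds at all points of a dense Zariski open subset of $Z$. Every point of $\Xi$ over this subset is then an eigenvector of a non-scalar matrix in $M_r(F)$. There are only countably many such eigenspaces. By Baire's theorem, applied to a polydisc in $\Xi$, one of them contains $\Xi$. This contradicts the assumption on $V$. So Theorem \ref{thm:BP} applies to $Z^\sm$, and $\Delta$ is Zariski dense in $\SL_r$. It follows that $\Xi$ is Zariski dense in $\bP^{r-1}$.

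If $\dim Z=1$, then $\Xi=V_\Omega$. Hence $V=\bP^{r-1}$ and $Z=X$. If $\dim Z\geq2$, then Theorem \ref{thm:continuation} gives a sheet of $\Xi$ which crosses the boundary. It is nondegenerate of rank at least $2$. By Theorem \ref{thm:bertini}, the hypotheses of Theorem \ref{thm:splitting} are satisfied, and we get $Z=X$.
\end{proof}

\section{The Ax--Lindemann theorem for compact quotients}

In this section, $X$ is a single variety of type (II). We have no analogue of Theorem \ref{thm:BP} at our disposal, but compactness allows us to take limits near every boundary point.

\begin{thm}\label{thm:compact}
Let $V\subset\bP^{r-1}$ be a closed subvariety of positive dimension meeting $\Omega$. Then there is a linear morphism $X'\to X$, with $X'$ of type {\rm(II)} over a finite extension of $K$ and $V\subset P'$, such that the image of $V_\Omega$ is Zariski dense in $X'$.
\end{thm}

\begin{art}[Notation]
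Let $Z$ be the Zariski closure of $\pi(V_\Omega)$ and let $m=\dim Z$. Let $\Xi\supset V_\Omega$ be an irreducible component of $\pi^{-1}(Z)$, with stabilizer $\Delta\subset\Gamma$, and let $W\subset C^r$ be the linear span of $\Xi$. No nonzero rational form vanishes on $W$. Thus the rational forms restrict to a $K$-subspace $U\subset W^\vee$ of dimension $r$ which spans $W^\vee$. Let $\sA_0\subset M_r(K)$ be the $K$-algebra spanned by the lifts of the elements of $\Delta$.

Some compact subset of $\Omega$ maps onto $X^\an$, and only finitely many components of $\pi^{-1}(Z)$ meet it. Hence there is a compact set $\Sigma\subset\Omega$ with $\Xi\subset\Delta\Sigma$.
\end{art}

\begin{lem}\label{lem:simple}
The $\sA_0$-module $K^r$ is simple.
\end{lem}

\begin{proof}
Choose a finite tuple of elements of $\Delta$ whose lifts span $\sA_0$. Its conjugacy class under $\Gamma$ is closed and discrete. As $\Gamma$ is cocompact, its conjugacy class under $\PGL_r(K)$ is closed. Conjugating by powers of a block scalar matrix, we see that this class contains the block diagonal tuple associated to a Jordan--H\"older filtration. So $K^r$ is semisimple.

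If it is not simple, then there is an idempotent $\eta\neq0,1$ in $M_r(K)$ which commutes with $\sA_0$. By \eqref{eq:compact}, there is a constant $\kappa'$ with
\[
|\ell(\eta z)|\leq\kappa'\,|\ell(z)|\qquad\text{for all rational $\ell$}
\]
and all $z\in\Sigma$. This condition on $z$ is invariant under $\Delta$, so it holds on $V_\Omega$. The points of $V_\Omega$ are dense in $V(C)$ by Lemma \ref{lem:connected}. Therefore the rational function $(\ell\circ\eta)/\ell$ on $V$ is bounded, and hence constant.

Take $\ell=\ell_1+\ell_2$ with nonzero rational forms satisfying $\ell_1\circ\eta=\ell_1$ and $\ell_2\circ\eta=0$. We find that all such ratios $\ell_1/\ell_2$ are constant on $V$. So $V$ is a point, which is a contradiction.
\end{proof}

\begin{lem}\label{lem:structure}
Let $\sA\supset\sA_0$ be a $K$-subalgebra of $M_r(K)$ which preserves $W$ and contains an element of rank one on $W$. Then there is a finite extension $K'\subset C$ of $K$ such that $U$ is a $K'$-structure on $W^\vee$. For the dual $K'$-structure $W_{K'}$ on $W$, we have $\sA=\End_{K'}(W_{K'})$.
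\end{lem}

\begin{proof}
By Lemma \ref{lem:simple}, the algebra $\sA$ is simple, say $\sA\cong M_{r'}(D)$ for a division algebra $D$. So it acts faithfully on $W$. The left ideal generated by the given element contains a primitive idempotent $\varepsilon$, which again has rank one on $W$. Then $D\cong\varepsilon\sA\varepsilon$ embeds in $\End(\varepsilon W)=C$. Its image is a field $K'$.

The matrix units decompose $W$ into $r'$ lines, on each of which the centre of $\sA$ acts through this embedding. Hence $\dim W=r'$, and $U$ is stable under multiplication by $K'$. As a simple right $\sA$-module, $U$ has dimension $r'$ over $K'$. Since $U$ spans $W^\vee$, it is a $K'$-structure. The last assertion follows by comparing dimensions.
\end{proof}

\begin{prop}\label{prop:linear}
There is an algebra $\sA$ as in Lemma \ref{lem:structure}, and $\Xi=\bP(W)_\Omega$.
\end{prop}

\begin{proof}
\textbf{The case $m\geq2$.} By Theorem \ref{thm:continuation}, there is a sheet $f\colon M\to\bP(W)$ of $\Xi$ which crosses the boundary. It is nondegenerate. By Theorem \ref{thm:bertini}, Lemma \ref{lem:rational} and \eqref{eq:drop}, there are a rational form $\ell$ and a branch $B\subset M_\ell$ such that $f(B)$ spans $W\cap\ker\ell$ and $\rk(f|_B)=m-1$.

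Let $R\subset\ker\ell$ be the smallest rational subspace of $C^r$ containing $W\cap\ker\ell$. Choose an idempotent $\varepsilon\in M_r(K)$ with kernel $R$. There is a vector $v\notin R$ with $\varepsilon z=\ell(z)v$ for all $z\in W$. Put $a=1+(\varpi^{-1}-1)\varepsilon$. By cocompactness, there are $\gamma_k\in\Gamma$ and $n_k\to\infty$ such that $\gamma_ka^{-n_k}$ converges to some $g\in\PGL_r(K)$. With $\bB^1$ the unit disc, we define
\[
\Psi\colon B\times\bB^1\longrightarrow\bP^{r-1},\qquad(\mu,c)\longmapsto g\,[f(\mu)+cv].
\]
This morphism has rank $m$, and its composition with the projection from $gv$ has rank $m-1$. A rational form which vanishes on $f(B)$ and at $v$ vanishes on $R+Cv\supset W$, so it is zero. By Lemma \ref{lem:connected}, the set $\Psi^{-1}(\Omega)$ is nonempty.

Let $(\mu,c)$ be a point of $\Psi^{-1}(\Omega)$. Choose $\mu_k\to\mu$ in $M$ with $\ell(f(\mu_k))=\varpi^{n_k}c$ for large $k$. Then $a^{n_k}f(\mu_k)\to f(\mu)+cv$. In particular, $f(\mu_k)\in\Omega$ for large $k$, and the points $\gamma_kf(\mu_k)\in\pi^{-1}(Z)$ converge to $\Psi(\mu,c)$. So $\Psi(\mu,c)\in\pi^{-1}(Z)$. After multiplying $g$ on the left by an element of $\Gamma$, the morphism $\Psi$ is therefore a sheet of $\Xi$.

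It follows that $W=g\bigl((W\cap\ker\ell)\oplus Cv\bigr)$. Hence $\varepsilon'=g\varepsilon g^{-1}\in M_r(K)$ maps $W$ onto the line $Cgv\subset W$. The algebra $\sA$ generated by $\sA_0$ and $\varepsilon'$ satisfies the hypotheses of Lemma \ref{lem:structure}. In particular, $W$ has no $\sA$-stable subspace other than $0$ and $W$.

The span of the orbit $\Delta gv$ is stable under $\sA_0$ and $\varepsilon'$, so it is $W$. By \ref{rank}(b), the projection from $gv$ has rank $m-1$ on $\Xi$. The same then holds for every point of $\Delta gv$, so all these points are vertices of $f$. Lemma \ref{lem:vertices} yields $m=\dim\bP(W)$. Since $\bP(W)_\Omega$ is irreducible, it is equal to $\Xi$.

\medskip\noindent
\textbf{The case $m=1$.} Here $V$ is a curve and $\Xi=V_\Omega$, so $\Delta$ preserves $V$. Let $\xi$ be a point of $V\setminus\Omega$. Choose points of $V_\Omega$ converging to $\xi$, and write them as $\delta_kx_k$ with $\delta_k\in\Delta$ and $x_k\in\Sigma\cap V$.

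After passing to a subsequence, the $\delta_k$ are distinct and have lifts which converge to a nonzero matrix $\beta\in\sA_0$. It is singular because $\Delta$ is discrete, so its image lies in a rational hyperplane $H$. For $z\in V_\Omega$, we have $\beta z\neq0$ and $\delta_kz\to[\beta z]$. Thus $\beta$ maps the irreducible space $V_\Omega$ into the finite set $V\cap H$, and so $\beta$ has rank one on $W$. By \eqref{eq:compact}, the convergence is uniform on $\Sigma$, and hence $\xi=[\beta W]$.

Lemma \ref{lem:structure} now applies to $\sA=\sA_0$. It shows that every point $\xi$ of $V\setminus\Omega$ is a $K'$-rational point of $\bP(W)$. There are infinitely many such points, as every rational hyperplane meets $V$. Hence $V$ is defined over $K'$ and has a smooth $K'$-point. By the implicit function theorem, $V$ has a point over the unramified quadratic extension of $K'$ which is not $K'$-rational.

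This point lies on a $K'$-rational line. If $\dim W\geq3$, it is therefore a zero of a nonzero element of $U$, and so it lies outside $\Omega$. This is impossible. Thus $\dim W=2$ and $V=\bP(W)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:compact}]
By Proposition \ref{prop:linear} and Lemma \ref{lem:structure}, the space $\Xi=\bP(W)_\Omega$ is Drinfeld's symmetric space of $W_{K'}$. The group $\Delta$ is a discrete torsion-free subgroup of $\sA^\times/K^\times$. The projection from this group to $\PGL(W_{K'})$ has the compact kernel $K'^\times/K^\times$, so it maps $\Delta$ isomorphically onto a discrete subgroup. This subgroup acts cocompactly on $\Xi$, hence on the Bruhat--Tits building, and so it is a cocompact lattice.

We take $X'=\Delta\backslash\Xi$. The morphism $X'\to X$ is algebraic by GAGA. The Zariski closure of the image of $V_\Omega$ in $X'$ dominates $Z$. Since $\dim Z=\dim X'$, it is all of $X'$.
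\end{proof}

\section{The Ax--Lindemann theorem for products}

We return to the setting of \ref{setting} and prove the main result, with parameters.

\begin{thm}\label{thm:products}
Let $V\subset P_0\times P_1\times\dots\times P_s$ be a closed subvariety meeting $\Omega$, let $V_0$ be its image in $P_0$, and let $Z$ be the Zariski closure of $\pi(V_\Omega)$. Then every irreducible component of $\pi^{-1}(Z)$ has the form $(V_0\times Y)_\Omega$ for a geodesic subvariety $Y\subset P_1\times\dots\times P_s$.
\end{thm}

If Theorem \ref{thm:splitting} does not apply, then we will find a correspondence between two of the factors. The next two lemmas identify such correspondences. The first is a local form of the fundamental theorem of projective geometry.

\begin{lem}\label{lem:collineation}
Let $n\geq2$, let $\bB\subset\bA^n$ be an $n$-dimensional polydisc, and let $G\colon\bB\to\bA^n$ be a morphism which is injective on points. Assume that $G$ maps every hyperplane section of $\bB$ into a hyperplane. Then $G=\Fr^e\circ g$ for some $e\geq0$ and some projective transformation $g$.
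\end{lem}

\begin{proof}
If $dG=0$, then the characteristic is positive and $G=\Fr\circ G'$, where $G'$ satisfies the same hypotheses. This can be repeated only finitely often. So we may assume $dG\neq0$, and we must show that $G$ is projective. After translations, we have $0\in\bB$, $G(0)=0$ and $dG_0\neq0$.

We claim that $G$ maps the trace on $\bB$ of an affine subspace $L$ into an affine subspace $L'$ of the same dimension. Assume this for $L$. Let $H\not\supset L$ be a hyperplane meeting $L\cap\bB$, and let $H'$ be a hyperplane containing $G(H\cap\bB)$. The map $H\cap\bB\to H'$ is open on points by \ref{rank}(d). If we had $L'\subset H'$, then a point of $L\setminus H$ close to $L\cap H$ would have the same image as a point of $H$. So $L'\not\subset H'$, and the claim holds for $L\cap H$. It follows in general by induction on the codimension.

Applying the claim to the lines through $0$, we see that $G(z)$ and $dG_0(z)$ are proportional. The map $z\mapsto[G(z)]\in\bP^{n-1}$ has rank $n-1$, so $dG_0$ is invertible. We may assume that it is the identity. Then $G(z)=z/\varphi(z)$ near $0$, with $\varphi$ analytic and $\varphi(0)=1$.

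Let $L$ be a line passing near $0$, but not through $0$. For $z\in L$, the vectors $(\varphi(z),z)$ are homogeneous coordinates of collinear points. So they span a plane, and this plane projects isomorphically onto the span of $L$. Hence $\varphi|_L$ is affine. By continuity, this also holds for the lines through $0$. So $\varphi$ has no homogeneous terms of degree at least $2$, and $G$ is projective.
\end{proof}

\begin{lem}\label{lem:curves}
Let $X_1$ and $X_2$ be uniformized curves. Let $Y\subset\bP^1\times\bP^1$ be a curve dominating both factors such that $Y_\Omega$ is an irreducible component of the preimage of a curve $Z\subset X_1\times X_2$. Then the stabilizer $\Delta$ of $Y$ in $\Gamma_1\times\Gamma_2$ projects onto subgroups of finite index in $\Gamma_1$ and $\Gamma_2$, and $Y$ is a twisted diagonal.
\end{lem}

\begin{proof}
The curve $Z$ is finite and flat over a dense Zariski open subset of $X_1$, whose preimage $\Omega_1^\circ$ in $\Omega_1$ is irreducible. So $Z\times_{X_1}\Omega_1^\circ$ has finitely many irreducible components. They correspond to the $\Gamma_2$-orbits of components of $\pi^{-1}(Z)$, that is, to the cosets of $\pr_1(\Delta)$ in $\Gamma_1$. This proves the first assertion, by symmetry.

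Let $z_1,z_2$ be the two coordinates. The separable closure of $C(z_1)$ in $C(Y)$ defines a separable covering of $\bP^1$. Its branch locus is finite and stable under $\pr_1(\Delta)$, so it is empty, and the covering is trivial. Thus $C(Y)$ is purely inseparable over $C(z_1)$, and likewise over $C(z_2)$. It follows that the normalization of $Y$ is $\bP^1$, and that each projection is a power of $\Fr$ followed by an isomorphism.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:products}]
We argue by induction on $s$, the case $s=0$ being trivial. Translates of geodesic subvarieties by $\Gamma$ are geodesic, so it suffices to treat one component $\Xi$ of $\pi^{-1}(Z)$.

A factor $P_i$ with $i\geq1$ to which $V$ projects constantly may be omitted. By Theorems \ref{thm:modular} and \ref{thm:compact}, applied to the projections of $V$, and by \ref{linear}, we may then assume that $Z$ dominates each of $X_1,\dots,X_s$. For factors of type (I), this is automatic. We put $n_i=\dim X_i$ and number the factors so that $n=n_1$ is the largest of $n_1,\dots,n_s$.

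By Theorem \ref{thm:continuation}, there is a sheet $\Phi\colon M\to P$ of $\Xi$ which crosses the boundary. Put $d=\dim M$. We have $\rk\Phi_i=n_i$ for $i\geq1$. We take branches with respect to $\Phi_1$. By \eqref{eq:drop}, the set $\Phi_1(B)$ spans the hyperplane $\ell=0$ for general branches.

Suppose that, for every $j\geq2$, the map $\Phi_j|_B$ is nondegenerate for general branches. Then $Z=X_1\times Z'$ by Theorem \ref{thm:splitting}. The variety $Z'$ is the Zariski closure associated to the projection of $V$ away from $P_1$, and we conclude by induction.

Otherwise, Lemma \ref{lem:dichotomy} gives an index $j\geq2$ such that $\Phi_j(B)$ lies in a hyperplane for \emph{every} branch $B$. Let $Z_{1j}$ be the closure of the image of $Z$ in $X_1\times X_j$.

\medskip\noindent
\textbf{The dimension of $Z_{1j}$.} On every branch, $\Phi_j$ has rank at most $n_j-1$. By semicontinuity, the fibres of $\Phi_j|_{M_\ell}$ have dimension at least $d-n_j$ at every point, for every $\ell$.

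Let $\mu$ be general for $\Phi_j$. The germ at $\mu$ of the fibre of $\Phi_j$ has finitely many irreducible components, all of dimension $d-n_j$. By the above, every hyperplane through $\Phi_1(\mu)$ contains the image of one of them. So $\Phi_1$ is constant on one of them. Hence $\rk(\Phi_1,\Phi_j)\leq n_j$. Since this rank is at least $n\geq n_j$, we obtain
\[
\dim Z_{1j}=n_j=n.
\]

\medskip\noindent
\textbf{The twisted diagonal.} We claim that the image of $\Xi$ in $P_1\times P_j$ lies in a twisted diagonal $Y_{1j}$ of dimension $n$. If $n=1$, then the image of $V$ in $P_1\times P_j$ is a curve whose intersection with $\Omega_1\times\Omega_j$ is a component of the preimage of $Z_{1j}$. So all these components come from twisted diagonals by Lemma \ref{lem:curves}, and one of them contains the image of $\Xi$.

Assume $n\geq2$. On a dense Zariski open subset, each projection of $Z_{1j}$ is a finite purely inseparable morphism followed by an \'etale morphism. Near a point over this subset, the preimage of $Z_{1j}$ in $\Omega_1\times\Omega_j$ is therefore the graph of an injective map $\theta$ on points. Moreover, $G=\Fr^e\circ\theta$ is analytic for some $e\geq0$.

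We pass to a smaller polydisc in $M$ on which $\Phi_j=\theta\circ\Phi_1$ and all points are general for $\Phi_1$. By \ref{rank}(d), its image under $\Phi_1$ contains an $n$-dimensional polydisc $\bB$, which we take small enough that $G(\bB)$ lies in an affine chart. Let $H$ be a hyperplane meeting $\bB$. Then some branch $B$ maps into $H\cap\bB$ with rank $n-1$. As $\Phi_j(B)$ lies in a hyperplane, so does $G(H\cap\bB)$, by \ref{rank}(b).

By Lemma \ref{lem:collineation}, the map $\theta$ is a projective transformation composed with an integer power of $\Fr$. Its graph is thus contained in a twisted diagonal $Y_{1j}$. The preimage of $Y_{1j}$ in $P$ contains the image of a sheet, so it contains $\Xi$. This proves the claim.

\medskip\noindent
\textbf{The induction step.} Let $Z'$ be the closure of the image of $Z$ in $\prod_{i\neq j}X_i$. Since $Z_{1j}$ is generically finite over $X_1$, we have $\dim Z'=\dim Z$. By induction, the image of $\Xi$ in $\prod_{i\neq j}P_i$ lies in $V_0\times Y'$, where $Y'$ is geodesic and $\dim(V_0\times Y')=\dim Z$.

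Let $Y$ be the set of points which project to both $Y'$ and $Y_{1j}$. The variety $Y_{1j}$ is the graph of a projective isomorphism composed with an integer power of $\Fr$. So $Y$ is obtained from $Y'$ by adjoining the index $j$ to the twisted diagonal containing the index $1$; we precompose the parametrization with a power of $\Fr$ if necessary. Hence $Y$ is geodesic of the same dimension as $Y'$. The irreducible space $(V_0\times Y)_\Omega$ contains $\Xi$ and has the same dimension, so it is equal to $\Xi$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{intro:main}]
We embed $P_1\times\dots\times P_s$ in a projective space $P_0$ and apply Theorem \ref{thm:products} to the diagonal copy of $V$. We choose a component of the preimage which contains this copy of $V_\Omega$. It has the form $V\times Y_\Omega$ with $Y\supset V$ geodesic, and it maps onto the Zariski closure in question by \ref{setting}. So this closure is $V\times\pi(Y_\Omega)$. In particular, $\pi(Y_\Omega)$ is a closed subvariety of dimension $\dim Y$, and $Y$ is weakly special.
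\end{proof}

\begin{cor}\label{cor:j}
Let $F=\bF_q(T)$ and let $X_1=\dots=X_s$ be the Drinfeld modular curve of level $T$. Then every weakly special subvariety of $(\bP^1)^s$ is defined by equations of the form $z_i={\rm const}$ and $z_k=gz_i$ with $g\in\PGL_2(F)$. In particular, Corollary \ref{intro:j} holds.
\end{cor}

\begin{proof}
Consider two indices $i,k$ in the same twisted diagonal. They are related by a bijection $\theta=g\circ\Fr^e$ of $\bP^1(C)$, with $g\in\PGL_2(C)$ and $e\in\bZ$. By \ref{rank}(b), the image of the graph of $\theta$ in $X_i\times X_k$ lies in an algebraic curve. So Lemma \ref{lem:curves} shows that $\theta$ conjugates a subgroup of finite index in $\Gamma_i$ onto a subgroup of finite index in $\Gamma_k$.

For such a subgroup, the fixed points of the elements of order $p$ are exactly the points of $\bP^1(F)$. Hence $\theta$ maps $\bP^1(F)$ bijectively onto itself. Evaluating at $0$, $1$ and $\infty$, we get $g\in\PGL_2(F)$. Since $F$ is not perfect, it follows that $e=0$.

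In Corollary \ref{intro:j}, we may assume that $S$ is a closed subvariety of a projective space $P_0$. Let $V$ be the closure of the graph of $(z_1,\dots,z_s)$. It meets $\Omega$ by Lemma \ref{lem:connected}. By Theorem \ref{thm:products}, the Zariski closure of $\pi(V_\Omega)$ is $S\times\pi(Y_\Omega)$ for a weakly special $Y$ containing the image of $V$ in $(\bP^1)^s$. Our hypotheses force $Y=(\bP^1)^s$. As $j$ is a nonconstant regular function on each $X_i$, the claim follows.
\end{proof}

\end{document}
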